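\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\V}{\mathsf{V}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[The converse of the Mermin--Wagner theorem]{The Converse of the Mermin--Wagner Theorem for Four-Component Ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical $O(4)$ ferromagnet is considered on an arbitrary countable
network. The couplings are nonnegative and summable at each site; no
regularity or reflection positivity is assumed. With $R(x)$ standing for
the effective resistance from $x$ to infinity, we show that: (a) for
$\beta>16\sup_x R(x)$, there is a Gibbs measure whose magnetization obeys
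$3R(x)/\beta\leq m_x^{-2}-1\leq 16R(x)/\beta$ at every site and whose
covariance obeys an infrared bound; (b) for translation invariant
couplings, the model is magnetized at low temperature if and only if the
associated random walk is transient; (c) there is a transient graph on
which the plane rotator is magnetized at low temperature, while no $O(N)$
model with $N\geq3$ is magnetized at any temperature. The proof of (a) and
(b) rests on a new positivity property of two independent replicas. It
also works for $N=2$, but not for $N=3$ or $N\geq5$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setup}

The system treated here consists of unit vectors $\sigma_x\in\mathbb{R}^N$,
$N\geq2$, attached to the sites of a countable set $\V$. A pair of sites
contributes $-J_{xy}\,\sigma_x\cdot\sigma_y$ to the energy, where
$J_{xy}\geq0$ and $J_x:=\sum_yJ_{xy}<\infty$. The couplings also define a
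random walk, which jumps from $x$ to $y$ with probability $J_{xy}/J_x$. By
the Mermin--Wagner theorem \cite{MW}, in the form given to it in
\cite{BPK,Cassi,MerklW}, recurrence of this walk rules out spontaneous
magnetization. For translation invariant couplings on $\mathbb{Z}^d$ that
are \emph{reflection positive}, transience is also sufficient for
magnetization at low temperature \cite{FSS,FILS}, see
\cite[Section 3]{Biskup}. Reflection positivity is a rigid algebraic
condition, which has no bearing on transience. It is thus natural to
ask whether the converse of the Mermin--Wagner theorem holds for all
ferromagnetic couplings. We answer this question for $N=4$ and $N=2$.
Our goals are:
\begin{itemize}
\item A necessary and sufficient condition for the magnetization to be
bounded away from zero, valid for every network $(\V,J)$.
\item Two-sided bounds on the magnetization, and an infrared bound, with
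explicit constants that do not depend on the network.
\item An example showing that, for weaker forms of order, no criterion
independent of $N$ exists.
\end{itemize}

Most of the methods that avoid reflection positivity are abelian. For
$N=2$, one can pass to smaller couplings by the Ginibre inequality
\cite{Ginibre}, use duality \cite{FS,KK}, or compare with a disordered
model on the Nishimori line \cite{GS}. Irregular graphs are treated along
these lines in \cite{DG,DM}. The method of \cite{GS} needs random paths
with exponential intersection tails, which is more than transience, and
for $N\geq3$ it applies to the disordered model only. For $N\geq3$, the
Ginibre inequality fails \cite{Sylvester}, and its substitutes for $N=3,4$
\cite{Dunlop,KPV} do not give monotonicity in isotropic couplings. The
renormalization group of \cite{Balaban} covers all $N$, but it is built on
the cubic lattice. For graphs of bounded degree, a converse concerning the
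volume average of the magnetization, under an averaged transience
condition, is put forward in \cite{BCV}; it does not address long-range
couplings, and we do not use it. The hypothesis that we impose, boundedness
of the effective resistance to infinity, is known to imply that Bernoulli
percolation has a supercritical phase \cite{EST}. To our knowledge, it has
not been shown to imply the breaking of a non-abelian symmetry.

We stress that the problem is not settled here for $N=3$ and $N\geq5$. The
case $N=3$ would follow from our result if the magnetization of the
Heisenberg model were known to increase with the couplings, see the end of
Section~\ref{sec3}.

\subsection{The overview of the results}

Let $R(x)$ be the effective resistance from $x$ to infinity in the
electrical network with conductances $J_{xy}$, and set $R_*=\sup_xR(x)$. In
Theorem~\ref{main} we prove, for $N\in\{2,4\}$ and $\beta>4NR_*$, that the
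states obtained with aligned boundary spins have magnetization $m_x>0$
satisfying
\begin{equation}\label{twosided}
\frac{(N-1)R(x)}{\beta}\leq\frac1{m_x^2}-1\leq\frac{4NR(x)}{\beta},
\qquad x\in\V .
\end{equation}
The left inequality is the Mermin--Wagner bound, which holds in every
Gibbs state, see Proposition~\ref{MWpn}. The right one is new. Together they
show that a state with $\inf_x m_x>0$ exists at some temperature exactly
when $R_*<\infty$. For homogeneous couplings $R$ is constant, and we obtain
the transience criterion, Theorem~\ref{hom}. The threshold $4NR_*$ is four
times the one found in \cite{FSS,FILS} under reflection positivity.

The proof takes two independent replicas $\sigma,\sigma'$ and forms
$w_x=\sigma_x+i\sigma'_x\in\mathbb{C}^N$. We then insert a phase into each
term $\bar w_u\cdot w_v$ of the energy, and show that this can only decrease
the partition function. For $N=4$, the vector $w_x$ is a $2\times2$ matrix,
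whose law is invariant under multiplication by $SU(2)$ on either side. This
turns every coefficient of the high temperature expansion into a diagonal
matrix element of a positive semidefinite operator. At second order in the
phases, one gets an inequality which is quadratic in the two-point function,
Proposition~\ref{rep}. Tested on an electrical flow, it yields
$\underline m^2(1-\underline m^2)\leq NR_*/\beta$ for the smallest
magnetization $\underline m$. Since $\underline m\to1$ as $\beta\to\infty$ in
a finite volume, continuity keeps $\underline m$ above $1/\sqrt2$.

Several ingredients have a history. Duplicated variables go back to
\cite{Ginibre,Lebowitz}. That phases decrease the partition function of a
single plane rotator is classical, see \cite{MMP}, and two Ising replicas
are viewed as one clock spin in \cite{AS}. Positivity with respect to an
internal, rather than spatial, reflection appears in \cite{Lieb}. Expanding
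a maximum to second order is the step that leads to the infrared bound in
\cite{FSS}, and continuity arguments with a forbidden region are used in
\cite{BFS}.

One may wonder whether the case $N=4$ can be reduced to $N=2$ by lowering
the temperature. In Theorem~\ref{sep} we show that no such comparison holds
on general graphs. The same example shows that $R_*<\infty$ cannot be
weakened to transience, even on graphs where the plane rotator is ordered.

\section{Gibbs measures on a network}\label{sec2}

\subsection{The underlying network}

Throughout, $\V$ is countably infinite, $J_{xy}=J_{yx}\geq0$, $J_{xx}=0$,
$J_x<\infty$, and the graph formed by the pairs with $J_{xy}>0$ is
connected. For $A\subset\V$ and $x\in A$, we put
\begin{equation}\label{RA}
\mathcal{E}^A(\tau)=\sum_{\{u,v\}\subset A}J_{uv}(\tau_u-\tau_v)^2,\qquad
\frac1{R^A(x)}=\inf_\tau\mathcal{E}^A(\tau),
\end{equation}
where the infimum is over finitely supported $\tau:\V\to\mathbb{R}$ with
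$\tau_x=1$. We write $R^A_*=\sup_{x\in A}R^A(x)$, and omit the superscript if
$A=\V$.

Let $(\Delta\tau)_x=\sum_yJ_{xy}(\tau_x-\tau_y)$. For a finite
$\Lambda\subset\V$, let $G_\Lambda$ be the inverse of the matrix
$(\Delta_{xy})_{x,y\in\Lambda}$. Its entries increase, as
$\Lambda\uparrow\V$, to the Green function $G(x,y)$. One has $R(x)=G(x,x)$,
which is finite for all $x$ if the walk is transient and infinite for all
$x$ otherwise.

We also need finite networks $(X,b)$, with symmetric $b_{uv}\geq0$ and
$b_{uu}=0$. A \emph{flow} is an antisymmetric real matrix $j$ such that
$j_{uv}=0$ whenever $b_{uv}=0$. Its divergence is $q_u=\sum_vj_{uv}$, and its
energy is $\sum_{\{u,v\}}j_{uv}^2/b_{uv}$. Here and below, sums with $b_{uv}$
in the denominator run over unordered pairs with $b_{uv}>0$. Fix $o\in X$.
The effective resistance $r(x)$ between $x\neq o$ and $o$ is defined as in
(\ref{RA}), with $\tau_x=1$ and $\tau_o=0$; also $r(o)=0$. By Thomson's
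principle, $r(x)$ is the least energy of a flow with divergence
$\delta_x-\delta_o$. More generally, in a connected network, the least
energy of a flow with prescribed divergence $q$ on $X\setminus\{o\}$ is
$q^TL^{-1}q$, where $L$ is the Laplacian matrix of $(X,b)$ with the row and
column $o$ removed. These facts can be found in \cite[Chapter 2]{LP}.

\subsection{The Gibbs specification}

Let $\omega$ be the uniform probability measure on the unit sphere of
$\mathbb{R}^N$. For a finite $\Lambda\subset\V$, set
\[
H_\Lambda(\sigma)=\beta\sum_{\{u,v\}\cap\Lambda\neq\emptyset}
J_{uv}\,\sigma_u\cdot\sigma_v .
\]
The kernel $\Pi_\Lambda(\cdot|\xi)$ keeps the spins outside $\Lambda$ equal
to $\xi$ and gives those in $\Lambda$ the law proportional to
$e^{H_\Lambda}\prod_{x\in\Lambda}\omega(d\sigma_x)$. A probability measure
$\mu$ is a \emph{Gibbs measure} if $\mu\Pi_\Lambda=\mu$ for all finite
$\Lambda$. Expectations are denoted by $\langle\cdot\rangle$.

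Fix a unit vector $e$, and write $\Pi_\Lambda(\cdot|e)$ if $\xi_y=e$ for all
$y$. By compactness, these measures have weak limit points as
$\Lambda\uparrow\V$. As each $H_\Lambda$ is continuous, every limit point is
a Gibbs measure \cite[Chapter 4]{Georgii}; we call it an \emph{aligned
state}. By symmetry, in an aligned state $\langle\sigma_x\rangle=m_xe$ with
a real $m_x$.

On a finite network $(X,b)$, we use the measure proportional to
\begin{equation}\label{free}
\exp\Big(\sum_{\{u,v\}\subset X}b_{uv}\,\sigma_u\cdot\sigma_v\Big)
\prod_{x\in X}\omega(d\sigma_x),
\end{equation}
and the matrix $c$ of its correlations
$c_{uv}=\langle\sigma_u\cdot\sigma_v\rangle$. Boundary conditions fit into
this setting. Take
\begin{equation}\label{wired}
X=\Lambda\cup\{o\},\qquad b_{xy}=\beta J_{xy},\qquad
b_{xo}=\beta\sum_{y\notin\Lambda}J_{xy},\qquad x,y\in\Lambda,
\end{equation}
with an extra vertex $o$. Conditioning (\ref{free}) on $\sigma_o=e$ gives
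$\Pi_\Lambda(\cdot|e)$. By rotation invariance, under $\Pi_\Lambda(\cdot|e)$
we thus have $\langle\sigma_x\rangle=c_{xo}e$ and
$\langle\sigma_x\cdot\sigma_y\rangle=c_{xy}$.

\subsection{The question of absence of order}

The next statement is a form of the Mermin--Wagner bound, cf.
\cite{BPK,Cassi,MerklW}. We include the usual argument to get the constant.

\begin{proposition}\label{MWpn}
Let $N\geq2$, $\beta>0$, and $x\in\V$. In every Gibbs measure,
$m=|\langle\sigma_x\rangle|$ satisfies
\[
m^2\leq\big(1+(N-1)R(x)/\beta\big)^{-1}.
\]
In particular, $m=0$ if $R(x)=\infty$.
\end{proposition}

\begin{proof}
Choose an orthonormal basis such that $\langle\sigma_x\rangle=me_1$. Let
$\tau$ vanish outside a finite $\Lambda$, with $\tau_x=1$, and let
$2\leq a\leq N$. Rotate each $\sigma_y$ by the angle $t\tau_y$ in the plane
$(e_1,e_a)$, and let $\mathcal{D}$ be the derivative at $t=0$. These
rotations preserve $\omega$. Hence
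$\langle\mathcal{D}F\rangle=-\langle F\,\mathcal{D}H_\Lambda\rangle$ for
$F=\sigma_x^a$ and for $F=\mathcal{D}H_\Lambda$. The first choice gives
$m=-\langle\sigma_x^a\,\mathcal{D}H_\Lambda\rangle$, and the second one
\[
\langle(\mathcal{D}H_\Lambda)^2\rangle
=\beta\sum_{\{u,v\}}J_{uv}(\tau_u-\tau_v)^2
\langle\sigma_u^1\sigma_v^1+\sigma_u^a\sigma_v^a\rangle
\leq\beta\mathcal{E}(\tau).
\]
So $m^2\leq\beta\mathcal{E}(\tau)\langle(\sigma_x^a)^2\rangle$. Summing over
$a$ and using $\langle(\sigma^1_x)^2\rangle\geq m^2$, we get
$(N-1)m^2\leq\beta\mathcal{E}(\tau)(1-m^2)$. It remains to take the infimum
over $\tau$.
\end{proof}

\section{The Phase Transition}\label{sec3}

\subsection{The statement}

Bounded resistance is needed only on a part of the network. The other
sites and couplings may be arbitrary.

\begin{theorem}\label{main}
Let $N\in\{2,4\}$, let $A\subset\V$ be nonempty with $R_*^A<\infty$, and let
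$\beta>4NR^A_*$. Then every aligned state has the following properties.

\noindent(a) For all $x\in A$,
\begin{equation}\label{upper}
m_x\geq\frac1{\sqrt2},\qquad\frac1{m_x^2}-1\leq\frac{4NR^A(x)}{\beta}.
\end{equation}

\noindent(b) If $A=\V$, then, for all finitely supported
$f:\V\to\mathbb{R}$,
\begin{equation}\label{green}
\sum_{x,y}f_xf_y\big(\langle\sigma_x\cdot\sigma_y\rangle-m_xm_y\big)
\leq\frac{4N}{\beta}\sum_{x,y}f_xm_x\,G(x,y)\,f_ym_y .
\end{equation}
\end{theorem}

Different directions $e$ then give different Gibbs measures. Combining
(\ref{upper}) with Proposition~\ref{MWpn}, we obtain (\ref{twosided}). We
also see that, for $N\in\{2,4\}$, the following are equivalent:
(i) $R_*<\infty$; (ii) for some $\beta$, there is a Gibbs measure with
$\inf_x|\langle\sigma_x\rangle|>0$; (iii) there is such a measure for all
large $\beta$.

We deduce the theorem from a statement about finite networks.

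\begin{lemma}\label{fin}
Let $N\in\{2,4\}$, let $(X,b)$ be a finite network, and let
$o\in B\subset X$. Let $r(x)$ be the effective resistance between $x$ and
$o$ in the subnetwork $(B,b)$, and suppose that
$r_*:=\max_{x\in B}r(x)<1/(4N)$. Then $m_x:=c_{xo}>1/\sqrt2$ for all
$x\in B$. Moreover, for every flow $j$ in $(B,b)$, with divergence $q$,
\begin{equation}\label{finest}
\sum_{u,v\in B}\frac{q_uq_v}{m_um_v}\,(c_{uv}-m_um_v)
\leq4N\sum_{\{u,v\}\subset B}\frac{j_{uv}^2}{b_{uv}} .
\end{equation}
\end{lemma}

The terms with $u=o$ or $v=o$ on the left of (\ref{finest}) vanish, since
$m_o=1$.

\medskip
\noindent\textit{Proof of Theorem \ref{main}:}
Take the network (\ref{wired}) and $B=(A\cap\Lambda)\cup\{o\}$. A function
$\tau$ on $B$ with $\tau_o=0$, extended by zero to $\V$, has Dirichlet energy
at least $\beta\mathcal{E}^A(\tau)$ in $(B,b)$. Thus
$r(x)\leq R^A(x)/\beta$ for $x\in A\cap\Lambda$, and Lemma~\ref{fin}
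applies. For the optimal flow with $q=\delta_x-\delta_o$, (\ref{finest})
reads $c_{xo}^{-2}-1\leq4Nr(x)$. Letting $\Lambda\uparrow\V$ along the
sequence that defines the state, we get (a).

If $A=\V$ and $\Lambda$ contains the support of $f$, take the flow of least
energy with $q_x=f_xc_{xo}$ for $x\in\Lambda$. This energy equals
$\beta^{-1}q^TG_\Lambda q$. Then (\ref{finest}) turns into (\ref{green}) in
the same limit. \qed

\subsection{Proof of Lemma \ref{fin}}

The restriction on $N$ enters only through the following inequality, whose
proof is postponed to Section~\ref{app}.

\begin{proposition}[Two-replica inequality]\label{rep}
Let $N\in\{2,4\}$, and let $(X,b)$ be a finite network. For every real
antisymmetric matrix $K$ such that $K_{uv}=0$ whenever $b_{uv}=0$,
\begin{equation}\label{wedge}
\tr(K^TcKc)\leq2N\sum_{\{u,v\}}\frac{K_{uv}^2}{b_{uv}}\,c_{uv}.
\end{equation}
\end{proposition}

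First we rewrite (\ref{wedge}) in terms of flows. Let $m$ be the column
vector $(c_{xo})_{x\in X}$, and put $Q=c-mm^T$. This is the Gram matrix of
the random vectors $\sigma_x-m_x\sigma_o$, and hence is positive
semidefinite. Since $m^TKm=0$ and $\tr(K^TQKQ)\geq0$, we have
\[
\tr(K^TcKc)=2(Km)^TQ(Km)+\tr(K^TQKQ)\geq2(Km)^TQ(Km).
\]
Suppose that $m_x>0$ on $B$, and let $j$ be a flow in $(B,b)$. Choose
$K_{uv}=j_{uv}/(m_um_v)$ for $u,v\in B$, and $K_{uv}=0$ otherwise. Then
$(Km)_u=q_u/m_u$ for $u\in B$, and $(Km)_u=0$ elsewhere. Therefore,
\begin{equation}\label{flow}
\sum_{u,v\in B}\frac{q_uq_v}{m_um_v}\,Q_{uv}
\leq N\sum_{\{u,v\}\subset B}\frac{j_{uv}^2\,c_{uv}}{b_{uv}\,m_u^2m_v^2}.
\end{equation}
No assumption on $r_*$ has been used so far.

Next we replace $b$ by $tb$, $t\geq1$, which divides all resistances by $t$.
Let $\underline m(t)$ be the corresponding value of $\min_{x\in B}m_x$. It is
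continuous in $t$. As $t\to\infty$, the measure (\ref{free}) concentrates on
the configurations with $\sigma_u=\sigma_v$ whenever $b_{uv}>0$. Each
$x\in B$ is connected to $o$, because $r(x)<\infty$. Hence
$\underline m(t)\to1$.

Assume that $\underline m(t)=1/\sqrt2$ for some $t\geq1$, the minimum being
attained at $x$. Apply (\ref{flow}), for the couplings $tb$, to the optimal
flow with divergence $\delta_x-\delta_o$. As $c_{uv}\leq1$, we get
\[
1=\frac1{\underline m(t)^2}-1\leq\frac{Nr_*}{t\,\underline m(t)^4}
\leq4Nr_*<1,
\]
which is impossible. By the intermediate value theorem,
$\underline m(1)>1/\sqrt2$. Now (\ref{finest}) follows from (\ref{flow}), and
the lemma is proved. \qed

\medskip
Let us comment on the case $N=3$. Given the fourth components of the spins,
the directions of the first three form a Heisenberg model with couplings
$J_{xy}\rho_x\rho_y\leq J_{xy}$, where $\rho_x^2=1-(\sigma_x^4)^2$. So
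monotonicity of the Heisenberg magnetization in the couplings would carry
(\ref{upper}), with the constants of $N=4$, over to $N=3$. We do not know
how to prove this monotonicity.

\section{Homogeneous and inhomogeneous networks}\label{sec4}

\subsection{Homogeneous couplings}

We call the couplings \emph{homogeneous} if the permutations of $\V$ that
preserve $J$ have finitely many orbits. This includes invariant couplings on
any countable group, periodic couplings on $\mathbb{Z}^d$, and
quasi-transitive graphs.

\begin{theorem}\label{hom}
Let $N\in\{2,4\}$, and let the couplings be homogeneous. If the random walk
is recurrent, then $\langle\sigma_x\rangle=0$ for all $x$, all $\beta$, and
all Gibbs measures. If it is transient, then $R_*<\infty$, and for
$\beta>4NR_*$ the aligned states satisfy $m_x\geq1/\sqrt2$ for all $x$.
\end{theorem}

\begin{proof}
The function $R$ takes finitely many values. They are all infinite in the
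first case and all finite in the second. Apply Proposition~\ref{MWpn} and
Theorem~\ref{main}, respectively.
\end{proof}

For $J_{xy}=J(x-y)$ on $\mathbb{Z}^d$, $d\geq1$, the Fourier transform gives
\[
R_*=\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^dE(k)},\qquad
E(k)=\sum_yJ(y)\big(1-\cos(k\cdot y)\big).
\]
Thus the model is magnetized at low temperature exactly when this integral
converges, however irregular $J$ may be. For instance, on $\mathbb{Z}$ take
$J(\pm2^n)=2^{-n}(n+1)^a$ for $n\geq0$, and $J=0$ elsewhere. Splitting the
sum at the $n$ for which $2^n|k|\in(\pi/2,\pi]$, one finds that $E(k)$ is
comparable to $|k|\log^a(2\pi/|k|)$. So the $O(4)$ chain with these couplings
is magnetized at low temperature if and only if $a>1$.

On a torus, the two-replica inequality gives an infrared bound at every
temperature.

\begin{theorem}\label{IR}
Let $N\in\{2,4\}$. On $(\mathbb{Z}/L\mathbb{Z})^d$, consider the model with
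arbitrary symmetric couplings $\beta J(x-y)\geq0$ and the additional weight
$\exp(\beta h\sum_x\sigma_x\cdot e)$, $h>0$. Put
$m=\langle\sigma_0\cdot e\rangle$. Then, for every $k$ in the dual torus,
\[
\sum_x\big(\langle\sigma_0\cdot\sigma_x\rangle-m^2\big)e^{ik\cdot x}
\leq\frac{N}{\beta\,(m^2E(k)+h/m)} .
\]
\end{theorem}

\begin{proof}
All moments of the coordinates under $\omega$ are nonnegative, so expanding
the weight shows that $m>0$. Add a vertex $o$ with $b_{xo}=\beta h$, and use
(\ref{flow}) with $B=X$. As $c_{uv}\leq1$ and $c_{xo}=m$, its right-hand side
is at most $N$ times the energy of $j$ for the conductances
$\beta m^4J(u-v)$ within the torus and $\beta hm$ to $o$. Minimizing over the
flows with $q=mf$ on the torus, we obtain
$f^TQf\leq Nm^2f^T(\beta m^4\Delta+\beta hm)^{-1}f$ for all real $f$. Both
forms are diagonal in the Fourier basis, in which $\Delta$ has the
eigenvalues $E(k)$.
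\end{proof}

\subsection{Networks with unbounded resistance}

If $R$ is finite but unbounded, one can still ask for a state that is
magnetized at some site. On trees, this is governed by the branching number
\cite{PS}. On general graphs, the answer depends on $N$.

\begin{theorem}\label{sep}
There is a connected, locally finite, transient graph with the following
properties, for $J_{xy}=1$ on its edges and $J_{xy}=0$ otherwise. For $N=2$
and all large $\beta$, some Gibbs measure has nonzero magnetization. For
every $N\geq3$ and every $\beta$, all Gibbs measures have
$\langle\sigma_x\rangle=0$ at all sites.
\end{theorem}

We use two results on the nearest-neighbour model on $\mathbb{Z}^2$ with
free boundary conditions. Write $x_n=(n,0)$.
\begin{itemize}
\item[(F1)] For $N=2$, there are $\beta_0,\kappa>0$ such that, in the
infinite-volume limit at $\beta_0$, one has
$\langle\sigma_0\cdot\sigma_{x_n}\rangle\geq2\kappa/n$ for all $n\geq1$, see
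\cite[Theorem 1]{vEL}.
\item[(F2)] For every $\beta$, there are $C_\beta,\kappa_\beta>0$ such that
$\langle\sigma_0\cdot\sigma_{x_n}\rangle\leq C_\beta e^{-\kappa_\beta n}$ for
all $N\geq3$, all $n$, and all finite subgraphs containing $0$ and $x_n$, see
\cite[Theorem 1.1]{Li}. Exponential decay was first proved in \cite{OAI,DHY}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{sep}]
For $n\geq2$, choose by (F1) a finite box $B_n$ containing $0$ and $x_n$, in
which the $N=2$ correlation between these points is at least $\kappa/n$ at
$\beta_0$. By \cite{Ginibre}, the same bound holds for $\beta\geq\beta_0$.
Take $M=n^6$ copies of $B_n$, merge all copies of $0$ into one vertex
$z_{n-1}$, and all copies of $x_n$ into one vertex $z_n$. Our graph is the
chain formed by these blocks, $n\geq2$.

Fix $N$ and $\beta$. Let $p$ be the density of $(\sigma_0,\sigma_{x_n})$ in
$B_n$ with respect to $\omega\otimes\omega$. It depends only on
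$t=\sigma_0\cdot\sigma_{x_n}$. Each of the two vertices has at most four
neighbours, so $\log p$ is $4\beta$-Lipschitz in either spin, and
$e^{-8\beta}\leq p\leq e^{8\beta}$. The correlation across the $n$-th block is
\[
\lambda_n=\int t\,p^M\,d\omega\Big/\int p^M\,d\omega .
\]
Let $\Lambda_n$ be the union of the blocks up to the $n$-th one, with $z_n$
removed. Every $z_l$, $l\geq2$, is a cut vertex. By rotation invariance,
under $\Pi_{\Lambda_n}(\cdot|\xi)$ we therefore have
\begin{equation}\label{chain}
\langle\sigma_{z_1}\rangle=\lambda_2\cdots\lambda_n\,\xi_{z_n},\qquad
|\langle\sigma_x\rangle|\leq|\lambda_{l+1}\cdots\lambda_n|
\end{equation}
for $x$ in the $l$-th block, $l<n$. The constants below may depend on $N$
and $\beta$, but not on $n$.

Let $N=2$ and $\beta\geq\beta_0$. In terms of the relative angle,
$p(\theta)=1+2\sum_{k\geq1}a_k\cos k\theta$, with $a_k\geq0$ by
\cite{Ginibre} and $a_1\geq\kappa/n$. Hence $\lambda_n>0$. Moreover,
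$p(0)-p(\theta)\geq2a_1(1-\cos\theta)$, and so
\[
e^{-4\beta|\theta|}\leq p(\theta)/p(0)\leq e^{-\kappa_1\theta^2/n},
\qquad|\theta|\leq\pi,
\]
for some $\kappa_1>0$. It follows that
$1-\lambda_n\leq CM(n/M)^{3/2}=Cn^{-3/2}$. Thus $\prod_n\lambda_n>0$, and by
(\ref{chain}) there is a magnetized aligned state. By
Proposition~\ref{MWpn}, the graph is transient.

Now let $N\geq3$, and fix $\sigma_0=e_1$ in $B_n$. Given the moduli of the
first components and all other components, the signs of the first components
form an Ising ferromagnet with a plus spin at $0$. By the first Griffiths
inequality, $s:=p(t)-p(-t)\geq0$ on the hemisphere $t\geq0$. The function $s$
is Lipschitz, uniformly in $n$, and vanishes on the equator. If $\delta$ is
its maximum, then $s\geq\delta/2$ and $t\geq\kappa_2\delta$ on a cap of radius
$\kappa_2\delta$, for some $\kappa_2>0$. Consequently,
\[
\delta^{N+1}\leq C\int_{t\geq0}t\,s\,d\omega
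=C\langle\sigma_0\cdot\sigma_{x_n}\rangle\leq CC_\beta e^{-\kappa_\beta n}
\]
by (F2). Since $1\leq p(t)/p(-t)\leq1+e^{8\beta}\delta$ for $t\geq0$, we get
$0\leq\lambda_n\leq\exp(e^{8\beta}M\delta)-1\to0$. By (\ref{chain}), the mean
of $\sigma_x$ under $\Pi_{\Lambda_n}(\cdot|\xi)$ tends to zero uniformly in
$\xi$. It therefore vanishes in every Gibbs measure.
\end{proof}

\section{Appendix: Proof of Proposition \ref{rep}}\label{app}

Let $(\sigma_x,\sigma'_x)_{x\in X}$ be independent with law $\omega$, and let
$\mathbb{E}$ be the corresponding expectation. Put $w_x=\sigma_x+i\sigma'_x$.
With the dot product extended bilinearly to $\mathbb{C}^N$,
\begin{equation}\label{ww}
\bar w_u\cdot w_v=\sigma_u\cdot\sigma_v+\sigma'_u\cdot\sigma'_v
+i(\sigma_u\cdot\sigma'_v-\sigma'_u\cdot\sigma_v).
\end{equation}
The main point is that
\begin{equation}\label{pos}
\mathcal{I}(n):=\mathbb{E}\prod_{u\neq v}(\bar w_u\cdot w_v)^{n_{uv}}\geq0
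\end{equation}
for every family of nonnegative integers $n_{uv}$ indexed by ordered pairs.

We begin with one site. Define a complex linear map on $\mathbb{C}^4$ by
\[
\Phi(z)=\begin{pmatrix}z_1+iz_2&z_3+iz_4\\-z_3+iz_4&z_1-iz_2\end{pmatrix},
\]
and regard $\mathbb{C}^2$ as the subspace $z_3=z_4=0$. A direct computation
gives
\begin{equation}\label{iso}
2\,\bar z\cdot z'=\sum_{k,l=1}^2\overline{\Phi(z)_{kl}}\,\Phi(z')_{kl}.
\end{equation}
The map $\Phi$ sends $\omega$ to the Haar measure of a group $\mathcal{G}$,
namely $SU(2)$ for $N=4$ and its diagonal subgroup for $N=2$. In both cases,
$\mathcal{G}$ contains all diagonal matrices of $SU(2)$. Set
\[
W=e^{-i\pi/4}\,\Phi(\sigma+i\sigma')=e^{-i\pi/4}(g+ig'),
\]
where $g=\Phi(\sigma)$ and $g'=\Phi(\sigma')$ are independent and Haar
distributed. Diagonalize
$g^{-1}g'=U_2^{-1}\diag(e^{i\psi},e^{-i\psi})U_2$ with $U_2\in\mathcal{G}$.
From $1+ie^{\pm i\psi}=2e^{i(\pi/4\pm\psi/2)}\cos(\pi/4\pm\psi/2)$ we obtain
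\[
W=U_1\diag(\alpha_+,\alpha_-)\,U_2,\qquad
U_1=gU_2^{-1}\diag(e^{i\psi/2},e^{-i\psi/2})\in\mathcal{G},
\]
with \emph{real} numbers $\alpha_\pm=2\cos(\pi/4\pm\psi/2)$.

The law of $W$ is invariant under multiplication by elements of
$\mathcal{G}$ on either side. It is also invariant under $W\mapsto iW$, which
is induced by $(g,g')\mapsto(-g',g)$. Observe that
\[
i\diag(\alpha_+,\alpha_-)=\diag(i,-i)\diag(\alpha_+,-\alpha_-),
\]
and that $\diag(i,-i)$ and $-I$ belong to $\mathcal{G}$. Hence $W$ has the
same law as
\begin{equation}\label{law}
UDU',\qquad D=\diag(\epsilon_+\alpha_+,\epsilon_-\alpha_-),
\end{equation}
where $U,U'$ are Haar distributed, $\epsilon_\pm$ are fair signs, and these
four variables are independent of each other and of $(\alpha_+,\alpha_-)$.

For integers $k,l\geq0$ and a $2\times2$ matrix $Y$, let
$\rho_{k,l}(Y)=Y^{\otimes k}\otimes\bar Y^{\otimes l}$, the bar denoting
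entrywise conjugation. This map is multiplicative, and on $\mathcal{G}$ it is
a unitary representation. So $P=\mathbb{E}\rho_{k,l}(U)$ is an orthogonal
projection. The matrix $\mathbb{E}\rho_{k,l}(D)$ is diagonal, with entries of
the form $\mathbb{E}[(\epsilon_+\alpha_+)^s(\epsilon_-\alpha_-)^{s'}]$. They
vanish unless both exponents are even, and are nonnegative otherwise. By
(\ref{law}),
\begin{equation}\label{psd}
T_{k,l}:=\mathbb{E}\rho_{k,l}(W)=P\,\big(\mathbb{E}\rho_{k,l}(D)\big)\,P
\quad\text{is positive semidefinite.}
\end{equation}

To prove (\ref{pos}), draw $n_{uv}$ arrows from $u$ to $v$, and let $|n|$ be
the total number of arrows. Attach a copy of $\mathbb{C}^2$ to each end of
each arrow. For $\Omega_0=e_1\otimes e_1+e_2\otimes e_2$, (\ref{iso}) says
that
\[
2\,\bar w_u\cdot w_v=\big(\Omega_0,(\overline{W}_u\otimes W_v)\,\Omega_0\big),
\]
as the phases $e^{-i\pi/4}$ cancel. Let $\Omega$ be the tensor product of the
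vectors $\Omega_0$ over all arrows, and regroup the tensor factors according
to their vertices. If $k_x$ arrows enter $x$ and $l_x$ arrows leave it, then
the independence of the matrices $W_x$ gives
\[
\mathcal{I}(n)=2^{-|n|}\Big(\Omega,\bigotimes_{x\in X}T_{k_x,l_x}\,\Omega\Big).
\]
A tensor product of positive semidefinite matrices is positive
semidefinite. Thus (\ref{psd}) implies (\ref{pos}).

For a real antisymmetric matrix $a$, consider now
\[
Z(a)=\mathbb{E}\exp\Big(\sum_{\{u,v\}}b_{uv}\operatorname{Re}
\big(e^{ia_{uv}}\,\bar w_u\cdot w_v\big)\Big).
\]
The exponent equals
$\frac12\sum_{u\neq v}b_{uv}e^{ia_{uv}}\,\bar w_u\cdot w_v$, with the sum over
ordered pairs. Expanding the exponential, we get the absolutely convergent
series
\[
Z(a)=\sum_n\mathcal{I}(n)\prod_{u\neq v}
\frac{(b_{uv}/2)^{n_{uv}}}{n_{uv}!}\,e^{ia_{uv}n_{uv}} .
\]
By (\ref{pos}), $Z(a)\leq Z(0)$.

Finally, take $a_{uv}=K_{uv}/b_{uv}$, with $a_{uv}=0$ if $b_{uv}=0$. The
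function $t\mapsto Z(ta)$ has a maximum at $t=0$. By (\ref{ww}), at $t=0$ the
weight is that of two independent copies of (\ref{free}), and we denote their
joint expectation by $\langle\cdot\rangle_2$. Again by (\ref{ww}), the first
$t$-derivative of the exponent at $t=0$ is
$-\sum_{u,v}K_{uv}\,\sigma_u\cdot\sigma'_v$, and the second one is
$-\sum_{\{u,v\}}b_{uv}a_{uv}^2(\sigma_u\cdot\sigma_v+\sigma'_u\cdot\sigma'_v)$.
Since the second derivative of $Z(ta)$ at $t=0$ is not positive,
\[
\Big\langle\Big(\sum_{u,v}K_{uv}\,\sigma_u\cdot\sigma'_v\Big)^2\Big\rangle_2
\leq2\sum_{\{u,v\}}\frac{K_{uv}^2}{b_{uv}}\,c_{uv}.
\]
By $O(N)$ invariance,
$\langle\sigma_u^k\sigma_{v}^l\rangle=\delta_{kl}\,c_{uv}/N$. Hence the
left-hand side equals
\[
\frac1N\sum_{u,v,u',v'}K_{uv}K_{u'v'}\,c_{uu'}c_{vv'}=\frac1N\tr(K^TcKc),
\]
and (\ref{wedge}) follows. \qed

\end{document}
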